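\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fii}{\mathfrak{i}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Coind}{Coind}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ann}{ann}
\DeclareMathOperator{\pr}{pr}
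\DeclareMathOperator{\gr}{gr}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\title{Bimodule deformations and the quantization\\ of Poisson homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every Poisson homogeneous space of a connected Poisson--Lie group has a star product on which the Etingof--Kazhdan quantum group acts. No condition is imposed on the group or on the stabilizer. We also prove that every coisotropic subalgebra of a finite-dimensional complex Lie bialgebra is the classical limit of a coideal subalgebra. Both results come from deforming a bimodule attached to a pair of Lagrangian subalgebras.
\end{abstract}

\section{Introduction}

Every Poisson manifold has a star product \cite{Ko}, and every Lie bialgebra has a quantum group \cite{EK}. Neither theorem says whether a Poisson action can be quantized together with the space on which it acts. The basic case is that of a transitive action. Such actions were classified by Drinfeld \cite{Dr93}, and the purpose of this paper is to solve the corresponding quantization problem.

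Let $G$ be a connected Poisson--Lie group with complexified Lie bialgebra $\fg$, and let $U_\hbar(\fg)$ be the Etingof--Kazhdan quantization of $\fg$ defined by an even associator. Let $M=G/H$ be a Poisson homogeneous space. An \emph{equivariant quantization} of $M$ consists of a differential star product $\star$ on $C^\infty(M,\C)[[\hbar]]$ and an action of $U_\hbar(\fg)$ by formal series of differential operators, deforming the action of $U(\fg)$, such that
\begin{equation}\label{eq:goal}
f\star f'-f'\star f=\hbar\{f,f'\}+O(\hbar^2),\qquad
u(f\star f')=\sum (u_{(1)}f)\star(u_{(2)}f').
\end{equation}
Our main result, Theorem~\ref{thm:main}, is that an equivariant quantization always exists. The stabilizer $H$ may be any closed subgroup.

A closely related problem concerns \emph{coisotropic} subalgebras of $\fg$, that is, subalgebras $\fh$ with $\delta(\fh)\subseteq\fh\wedge\fg$. Theorem~\ref{thm:coideal} shows that $U(\fh)$ is always the classical limit of a coideal subalgebra of $U_\hbar(\fg)$.

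As far as we know, both problems had been solved only in special cases. Etingof and Kazhdan \cite{EKh} treated homogeneous spaces satisfying a splitting condition, and Enriquez and Kosmann-Schwarzbach \cite{EKS} studied those coming from Manin quadruples. Semisimple orbits and spaces governed by dynamical $r$-matrices were quantized in \cite{DGS,DM,EE,KMST}. The method of Li-Bland and \v Severa \cite{LBS} applies when the action extends to the double. For nilpotent coadjoint orbits the essential algebraic results are due to Losev and Premet \cite{Lo,Pr}, and we use them as an input. Families of coideal subalgebras appear in \cite{Let,Oh}, while the general theory in \cite{CG} assumes that a quantization is given.

Our use of bimodules resembles that of Bursztyn and Waldmann \cite{BW}. They relate two deformed algebras by deforming a classical bimodule between them, and they use that the classical limit respects tensor products of bimodules. We work with bimodules that are not invertible. The space $M$ corresponds to a Lagrangian subalgebra $\fl$ of the double $\fd$ of $\fg$. In terms of formal groups there are two projections
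\[
D/G\longleftarrow D/H\longrightarrow D/L .
\]
The functions on the outer spaces are algebras in Drinfeld's braided category of $\fd$-modules, and $M$ is quantized once the functions on $D/H$ are deformed into a bimodule between them. Tensor products and two further constructions reduce this to certain primitive pairs $(\fg,\fl)$. Although Lie bialgebras admit no classification, primitive pairs do: each describes a nilpotent orbit or a twisted conjugacy class of a semisimple group. These we quantize directly.

The reduction is modeled on the inductive arguments of the orbit method \cite{Du}. The use of coisotropic subalgebras to produce monoidal functors is taken from \cite{LBS,Se}; see also \cite{ATL}. Twisted conjugacy classes are handled with the cyclotomic associator of \cite{En,EE}. Note that the action is allowed to deform in \eqref{eq:goal}. We do not discuss $*$-structures, or coactions of a quantization of $C^\infty(G)$.

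Section~\ref{sec:prelim} fixes the setting. Section~\ref{sec:bim} introduces the bimodule deformations and the three constructions. Primitive pairs are determined in Section~\ref{sec:prim} and quantized in Section~\ref{sec:base}. Section~\ref{sec:main} derives the two theorems.

\section{Preliminaries on Lagrangian subalgebras and the Drinfeld category}\label{sec:prelim}

\subsection{Poisson homogeneous spaces}

Lie algebras are finite-dimensional and complex unless stated otherwise. Let $\fd$ be \emph{quadratic}, i.e.\ equipped with a nondegenerate invariant symmetric form, and let $t\in\fd\otimes\fd$ be the inverse of the form. A subalgebra $\fc$ of $\fd$ is \emph{coisotropic} if $\fc^\perp\subseteq\fc$, and \emph{Lagrangian} if $\fc^\perp=\fc$. Any subalgebra containing a Lagrangian one is coisotropic. If $\fc$ is coisotropic, then $\fd_\fc=\fc/\fc^\perp$ is a quadratic Lie algebra, and each Lagrangian subalgebra $\fl$ gives another one,
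\[
\fl^\fc=(\fl\cap\fc)+\fc^\perp\subseteq\fc .
\]

For a subalgebra $\fh\subseteq\fd$ put $\cO(\fd/\fh)=\Hom_{U(\fh)}(U(\fd),\C)$, with $(xf)(u)=f(ux)$. This is the power series algebra of functions on the formal homogeneous space. A $\fd$-linear map into it is determined by its composite with the evaluation $\eps(f)=f(1)$.

Let $G$, $\fg$ and $M=G/H$ be as in the introduction. Write $m$ for products, and choose the sign of the cobracket so that
\begin{equation}\label{eq:paction}
x\{f,f'\}=\{xf,f'\}+\{f,xf'\}+m\bigl(\delta(x)(f\otimes f')\bigr),\qquad x\in\fg .
\end{equation}
Let $\fd=\fg\oplus\fg^*$ be the double and $r=\sum e_i\otimes e^i\in\fg\otimes\fg^*$ the canonical element, so that $t=r+r_{21}$ and $\delta(x)=[x\otimes1+1\otimes x,r]$. The group $G$ acts on $\fd$ by isometric automorphisms, with derivative $\ad$. Let $\fh$ be the complexified Lie algebra of $H$, and let $\pi_o\in\bigwedge^2(\fg/\fh)$ be the Poisson tensor at the base point.

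\begin{theorem}[Drinfeld \cite{Dr93}]\label{thm:drinfeld}
The subspace
\[
\fl=\{y+\eta\mid y\in\fg,\ \eta\in\ann\fh,\ \xi(y)=\pi_o(\xi,\eta)\text{ for all }\xi\in\ann\fh\}
\]
is an $H$-stable Lagrangian subalgebra of $\fd$, and $\fl\cap\fg=\fh$.
\end{theorem}

\subsection{The Drinfeld category}

Let $\fd$ be any quadratic Lie algebra. Fix an even Drinfeld associator $\Phi$ \cite{Dr90}. It is group-like and satisfies $\Phi(-a,-b)=\Phi(a,b)=\Phi(b,a)^{-1}$. The $\hbar$-adically complete $\C[[\hbar]]$-modules with an action of $\fd$ form a braided monoidal category $\cC(\fd)$, with associativity constraint $\Phi(\hbar t_{12},\hbar t_{23})$ and braiding $\beta=\mathrm{flip}\circ e^{\hbar t/2}$. We omit associativity constraints from composites of morphisms.

To keep track of $H$, we fix a \emph{symmetry group} of $\fd$. This is a real Lie group $\Gamma$ acting on $\fd$ by isometric automorphisms, with an equivariant homomorphism $j:\mathrm{Lie}\,\Gamma\to\fd$ such that the derivative of the action is $\ad\circ j$. A subalgebra is \emph{admissible} if it is $\Gamma$-stable and contains the image of $j$. If $\fc$ is admissible and coisotropic, then $\Gamma$ is also a symmetry group of $\fd_\fc$.

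A $\C[[\hbar]]$-module is \emph{pseudocompact} if it is an inverse limit of modules of finite length, with the limit topology. These modules form an abelian category in which Nakayama's lemma holds, and the completed tensor product, written $\otimes$, is right exact. We call $X_0=X/\hbar X$ the \emph{classical limit} of $X$. We say that $X$ is \emph{flat} if it has no $\hbar$-torsion; then $X\cong X_0[[\hbar]]$. A map of flat modules is invertible if its classical limit is. Products of submodules of an algebra are understood to be closed up.

Let $\cD(\fd)$ be the category of pseudocompact modules with compatible continuous actions of $\fd$ and $\Gamma$. We require that the module be an inverse limit of smooth $\Gamma$-modules of finite length over $\C[[\hbar]]$, and that $\mathrm{Lie}\,\Gamma$ act through $j$. This category is braided by the same formulas, and an identity between its morphisms can be tested in $\cC(\fd)$.

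For algebras $A,A'$ in $\cD(\fd)$, let $A\circledast A'$ denote $A\otimes A'$ with product $(m\otimes m)\tau$, where $\tau=1\otimes\beta_{A',A}\otimes1$.

\subsection{Coinduction and duality}

The following observation underlies \cite{LBS,Se}.

\begin{lemma}\label{lem:reduce}
Let $\fc$ be coisotropic, and let $p_i:X_i\to W_i$ be $\fc$-linear maps from $\fd$-modules to $\fd_\fc$-modules. Then tensor products of the $p_i$ intertwine the associativity constraints and braidings of $\fd$ with those of $\fd_\fc$.
\end{lemma}
\begin{proof}
Modulo $\fc^\perp\otimes\fd+\fd\otimes\fc^\perp$, the tensor $t$ equals an element of $\fc\otimes\fc$ lifting the corresponding tensor of $\fd_\fc$. Since $p_i$ vanishes on $\fc^\perp X_i$, each operator $t_{ij}$ is intertwined.
\end{proof}

For admissible coisotropic $\fc$ define
\[
\Coind:\cD(\fd_\fc)\to\cD(\fd),\qquad \Coind W=\Hom_{U(\fc)}(U(\fd),W).
\]
By the Poincar\'e--Birkhoff--Witt theorem, it preserves flatness and commutes with classical limits. The $\fc$-linear map $\eps\otimes\eps$ induces a morphism $\Coind W\otimes\Coind W'\to\Coind(W\otimes W')$. These morphisms make $\Coind$ a lax braided monoidal functor, as one sees by composing the axioms with $\eps$ and using Lemma~\ref{lem:reduce}. In particular, for an admissible Lagrangian subalgebra $\fl$,
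\[
A_\fl=\cO(\fd/\fl)[[\hbar]]
\]
with its undeformed product is a commutative algebra in $\cD(\fd)$. The same holds for $A_\fc=\cO(\fd/\fc)[[\hbar]]$. If $\fl\subseteq\fc$, then $A_\fl=\Coind A_{\fl/\fc^\perp}$.

Put $\sM_\fl=(U(\fd)/U(\fd)\fl)[[\hbar]]\in\cC(\fd)$, with its usual coproduct $\Delta$. It pairs with $A_\fl$ by $\langle f,u\rangle=f(Su)$, where $S$ is the antipode. For invariant pairings $e$ on $V\otimes V'$ and $e'$ on $W\otimes W'$, let $e*e'=e\circ(1\otimes e'\otimes1)$ be the nested pairing on $(V\otimes W)\otimes(W'\otimes V')$, formed in $\cC(\fd)$. The next lemma is the reason for taking $\Phi$ even.

\begin{lemma}\label{lem:dual}
There is a $\Gamma$-invariant central element $\nu\in1+\hbar U(\fd)[[\hbar]]$ such that the pairing $e_\fl(f\otimes u)=\langle\nu f,u\rangle$ satisfies
\begin{equation}\label{eq:dual}
e_\fl\circ(m\otimes1)=(e_\fl*e_\fl)\circ(1\otimes1\otimes\Delta).
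\end{equation}
\end{lemma}
\begin{proof}
In the formula for $e*e'$, use the antipode to move all operators to $V\otimes W$. This shows that $e*e'$ is the ordinary product pairing preceded by an element $\vartheta\in1+\hbar U(\fd)^{\otimes2}[[\hbar]]$ acting on $V\otimes W$. This element is independent of the modules and is fixed by all isometric automorphisms of $\fd$.

Nesting is associative, and braidings are adjoint to braidings under nested pairings. Ordinary transposition reverses words in the $t_{ij}$, and the reverse of $\Phi(b,a)$ is $\Phi(-b,-a)^{-1}=\Phi(a,b)$. Applying these facts to $U(\fd)$ and its dual gives
\[
\vartheta_{2,3}\,\vartheta_{1,23}\,\Phi=\Phi\,\vartheta_{1,2}\,\vartheta_{12,3},\qquad \vartheta_{2,1}=\vartheta .
\]

Suppose $\vartheta=1+\hbar^k\vartheta_k+\cdots$. Then $\vartheta_k$ is a symmetric $2$-cocycle in the cobar complex of $U(\fd)\cong S(\fd)$, whose cohomology is $\bigwedge\fd$. Hence $\vartheta_k=\Delta u-u\otimes1-1\otimes u$ for a unique $u\in\bigoplus_{i\ne1}S^i(\fd)$. By uniqueness, $u$ is invariant. With $\nu_k=1+\hbar^ku$, the element $(\nu_k\otimes\nu_k)\vartheta\Delta(\nu_k)^{-1}$ has the same properties as $\vartheta$ and equals $1$ modulo $\hbar^{k+1}$. In the limit we obtain $\nu$ with $(\nu\otimes\nu)\vartheta=\Delta(\nu)$, and this gives \eqref{eq:dual}.
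\end{proof}

\section{Bimodule deformations of Lagrangian pairs}\label{sec:bim}

\subsection{Bimodules and quotient algebras}

A \emph{pair} $(\fg,\fl)$ consists of two admissible Lagrangian subalgebras of $\fd$. We write $\fh=\fg\cap\fl$. The two pull-back maps make $\cO(\fd/\fh)$ a bimodule over $\cO(\fd/\fg)$ and $\cO(\fd/\fl)$.

\begin{definition}
A \emph{bimodule deformation} of $(\fg,\fl)$ is a flat $(A_\fg,A_\fl)$-bimodule $X$ in $\cD(\fd)$, with an invariant element $1_X$, whose classical limit is $(\cO(\fd/\fh),1)$. The pair is \emph{quantizable} if it has a bimodule deformation.
\end{definition}

\begin{proposition}\label{prop:algebra}
The pair $(\fg,\fl)$ is quantizable if and only if there is a flat algebra $R$ in $\cD(\fd)$ with $R_0=\cO(\fd/\fh)$ and algebra morphisms $A_\fg\to R\leftarrow A_\fl$ deforming the pull-backs. In particular, quantizability is symmetric in $\fg$ and $\fl$. One can choose $R$ so that $i:A_\fg\to R$ satisfies
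\begin{equation}\label{eq:central}
m\circ(i\otimes1)=m\circ(1\otimes i)\circ\beta_{A_\fg,R}.
\end{equation}
\end{proposition}
\begin{proof}
Such an algebra is a bimodule deformation under left and right multiplication. Conversely, let $X$ be given and put $A=A_\fg\circledast A_\fl$. The bimodule map $A\to X$ sending $1$ to $1_X$ is onto, by Nakayama's lemma. Its kernel $\cI$ satisfies $A_\fg\cI\subseteq\cI$ and $\cI A_\fl\subseteq\cI$. Since both factors of $A$ are commutative,
\begin{equation}\label{eq:twocentral}
m=m\beta\ \text{ on }A\otimes A_\fg,\qquad m=m\beta\ \text{ on }A_\fl\otimes A .
\end{equation}
Naturality of $\beta$ gives $\cI A_\fg=A_\fg\cI$ and $A_\fl\cI=\cI A_\fl$. So $\cI$ is a two-sided ideal, and $R=A/\cI$ has the required properties. The same construction for $(\fl,\fg)$ gives a quotient of $A_\fl\circledast A_\fg$, which satisfies \eqref{eq:central}.
\end{proof}

\subsection{Tensor products and coinduction}

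We say that a Lagrangian subalgebra $\fm$ lies \emph{between} $\fg$ and $\fl$ if
\[
\fm=(\fm\cap\fg)+(\fm\cap\fl).
\]
Then $\fh$ is orthogonal to $\fm$, so $\fh\subseteq\fm$. For example, if $\fc$ is a subalgebra containing $\fg$, then $\fc^\perp\subseteq\fg$, so $\fl^\fc$ lies between $\fg$ and $\fl$.

\begin{proposition}\label{prop:tensor}
Let $\fm$ be admissible and lie between $\fg$ and $\fl$. If $X$ and $X'$ are bimodule deformations of $(\fg,\fm)$ and $(\fm,\fl)$, then $X\otimes_{A_\fm}X'$ is a bimodule deformation of $(\fg,\fl)$.
\end{proposition}
\begin{proof}
Put $\fh_1=\fg\cap\fm$ and $\fh_2=\fm\cap\fl$, so that $\fh_1+\fh_2=\fm$ and $\fh_1\cap\fh_2=\fh$. The map $\fd/\fh\to\fd/\fh_1\times_{\fd/\fm}\fd/\fh_2$ is bijective. By the formal inverse function theorem,
\[
\cO(\fd/\fh_1)\otimes_{\cO(\fd/\fm)}\cO(\fd/\fh_2)=\cO(\fd/\fh).
\]
The bar complex $X\otimes A_\fm^{\otimes\bullet}\otimes X'$ has flat terms. Its classical limit is exact in positive degrees, because $\cO(\fd/\fh_2)$ is topologically free over $\cO(\fd/\fm)$. Its zeroth homology $X\otimes_{A_\fm}X'$ is therefore flat, with classical limit $\cO(\fd/\fh)$. The invariant element is $1_X\otimes1_{X'}$.
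\end{proof}

\begin{proposition}\label{prop:coind}
Let $\fc$ be an admissible subalgebra containing $\fg$ and $\fl$. If the pair $(\fg/\fc^\perp,\fl/\fc^\perp)$ in $\fd_\fc$ is quantizable, so is $(\fg,\fl)$.
\end{proposition}
\begin{proof}
Apply $\Coind$ to the algebra and the two morphisms of Proposition~\ref{prop:algebra}.
\end{proof}

\subsection{The transversal case}

\begin{proposition}\label{prop:trans}
If $\fc$ is admissible and coisotropic and $\fc+\fl=\fd$, then $(\fl^\fc,\fl)$ is quantizable.
\end{proposition}
\begin{proof}
The algebra $R=A_\fc\circledast A_\fl$ has classical limit $\cO(\fd/(\fc\cap\fl))$, and $\fc\cap\fl=\fl^\fc\cap\fl$. So it suffices to deform the pull-back into an algebra morphism $\iota:A_{\fl^\fc}\to R$.

Write $\sM=\sM_\fl$. For algebras $A$ and $B$, call a morphism $\rho:B\otimes\sM\to A$ in $\cC(\fd)$ \emph{multiplicative} if
\begin{equation}\label{eq:mult}
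\rho\,(m\otimes1)=m\,(\rho\otimes1)(1\otimes\beta_{\sM,A}^{-1})(1\otimes\rho\otimes1)(1\otimes1\otimes\Delta).
\end{equation}
Lemma~\ref{lem:dual} says that $e_\fl$ is multiplicative. Naturality of the braiding gives
\[
(1\otimes e_\fl)(\beta_{A_\fl,A_\fc}\otimes1)=(e_\fl\otimes1)(1\otimes\beta_{\sM,A_\fc}^{-1}),
\]
so $\rho=1\otimes e_\fl:R\otimes\sM\to A_\fc$ is multiplicative as well. The associated map $R\to\Hom_{\C[[\hbar]]}(\sM,A_\fc)$ is a morphism of flat objects of $\cD(\fd)$. It is invertible, since its classical limit is.

Put $\fl_1=\fl^\fc/\fc^\perp$. As $\fc+\fl=\fd$, we have $\sM=(U(\fc)/U(\fc)(\fc\cap\fl))[[\hbar]]$. This gives a $\fc$-linear map $p:\sM\to\sM_{\fl_1}$ preserving $\Delta$. Recalling that $A_{\fl^\fc}=\Coind A_{\fl_1}$, define a $\fd$-linear map
\[
\rho':A_{\fl^\fc}\otimes\sM\to A_\fc,\qquad \eps\circ\rho'=e_{\fl_1}\circ(\eps\otimes p).
\]
Compose \eqref{eq:mult} for $\rho'$ with $\eps$. By Lemma~\ref{lem:reduce}, the result is \eqref{eq:mult} for $e_{\fl_1}$, preceded by $\eps\otimes\eps\otimes p$. Hence $\rho'$ is multiplicative.

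There is a unique morphism $\iota$ in $\cD(\fd)$ with $\rho(\iota\otimes1)=\rho'$. The maps $\iota m$ and $m(\iota\otimes\iota)$ have the same composite with $\rho$, so they agree. The classical limit of $\iota$ commutes with evaluation and is therefore the pull-back. Finally, $\iota(1)$ is an invariant idempotent congruent to $1$, so it equals $1$.
\end{proof}

\section{Primitive pairs}\label{sec:prim}

We now determine the pairs that the constructions of Section~\ref{sec:bim} do not reach.

\begin{definition}
A pair $(\fg,\fl)$ in $\fd\neq0$ is \emph{primitive} if:
\begin{enumerate}
\item[P1)] the only $\Gamma$-stable Lagrangian subalgebras between $\fg$ and $\fl$ are $\fg$ and $\fl$;
\item[P2)] no proper $\Gamma$-stable subalgebra contains both $\fg$ and $\fl$;
\item[P3)] no proper $\Gamma$-stable subalgebra $\fc\supseteq\fg$ satisfies $\fc+\fl=\fd$, and the same holds with $\fg$ and $\fl$ exchanged.
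\end{enumerate}
\end{definition}

Fix a primitive pair. If $\fc\supseteq\fg$ is a proper $\Gamma$-stable subalgebra, then $\fl^\fc\ne\fl$ by P2), so $\fl^\fc=\fg$ by P1). Thus
\begin{equation}\label{eq:prim}
\fl\cap\fc=\fh,\qquad \fg=\fh+\fc^\perp ,
\end{equation}
and similarly with $\fg$ and $\fl$ exchanged.

\subsection{Ideals}

\begin{lemma}\label{lem:product}
There is no decomposition $\fd=\fd_1\oplus\fd_2$ into nonzero orthogonal $\Gamma$-stable ideals such that $\fg=\fg_1\oplus\fg_2$ and $\fl=\fl_1\oplus\fl_2$ with $\fg_i,\fl_i\subseteq\fd_i$.
\end{lemma}
\begin{proof}
Applying \eqref{eq:prim} to $\fg_1\oplus\fd_2$ would give $\fl_2=\fg_2$. Then $\fd_1\oplus\fg_2$ would violate P2).
\end{proof}

\begin{lemma}\label{lem:isotropic}
A $\Gamma$-stable isotropic ideal $\fii$ satisfies $\fii\cap\fg=\fii\cap\fl=0$.
\end{lemma}
\begin{proof}
If $\fii\cap\fg\ne0$, the subalgebra $\fc=\fg+\fii^\perp$ is proper. By P3), $\fl+\fii^\perp$ is proper too. Then \eqref{eq:prim} gives $\fl=\fh+(\fl\cap\fii)\subseteq\fc$, contrary to P2).
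\end{proof}

Isotropic ideals are abelian, so semisimple ideals are nondegenerate. On a simple ideal the form is a nonzero multiple of the Killing form; we call this multiple the \emph{level} of the ideal. Parabolic subalgebras enter the next proof much as they do in \cite{De}.

\begin{lemma}\label{lem:simple}
Both $\fg$ and $\fl$ project onto every simple ideal of $\fd$.
\end{lemma}
\begin{proof}
Let $\fk$ be the sum of the simple ideals of a given level, and $\pr:\fd\to\fk$ the orthogonal projection. Suppose $\pr\fg\ne\fk$. Applying P3) to $\pr\fg\oplus\fk^\perp$ shows that $\pr\fl\neq\fk$ as well.

The algebraic hull of $\pr\fg$ is coisotropic in $\fk$. It is proper, because its derived algebra lies in $\pr\fg$. So the Killing form of $\fk$ is degenerate on it, and it has a nonzero unipotent radical. By Borel and Tits \cite{BT}, the normalizer of a nontrivial unipotent subgroup lies in a proper parabolic subgroup that is stable under all automorphisms preserving the given subgroup. Thus $\pr\fg$, and likewise $\pr\fl$, lies in a proper $\Gamma$-stable parabolic subalgebra. Choose minimal ones, $\fp\supseteq\pr\fg$ and $\fq\supseteq\pr\fl$.

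Write $\fu_\fr$ for the nilradical of a parabolic subalgebra $\fr$. If $\fr\supseteq\fp$ is proper and $\Gamma$-stable, then \eqref{eq:prim} for $\fr\oplus\fk^\perp$ gives
\begin{equation}\label{eq:parab}
\fu_\fr\subseteq\fg,\qquad \pr\fg\subseteq(\fp\cap\fq)+\fu_\fr .
\end{equation}
Since $(\fp\cap\fq)+\fu_\fp$ is parabolic, it equals $\fp$ by minimality. Symmetrically, $\fu_\fq\subseteq\fl$ and $\fq=(\fp\cap\fq)+\fu_\fq$. Hence $\fp$ and $\fq$ have the same Levi factor with respect to a common Cartan subalgebra.

Choose simple roots for a Borel subalgebra in $\fp$. Let $\Sigma$ be the set of simple roots occurring in $\fu_\fp$, and let $\Sigma'\subseteq\Sigma$ consist of those not occurring in $\fq$. The irreducible summands of $\fu_\fp/[\fu_\fp,\fu_\fp]$ are indexed by $\Sigma$, and the image of $\fu_\fp\cap\fq$ is the sum of those indexed by $\Sigma\setminus\Sigma'$. So the parabolic subalgebra $\fr\supseteq\fp$ obtained by adding $\Sigma'$ to the Levi factor is $\Gamma$-stable.

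If $\Sigma'$ is empty, then $\fp\subseteq\fq$, contrary to P2). If $\Sigma'=\Sigma$, then $\fq$ is opposite to $\fp$ and $\fp+\fu_\fq=\fk$, contrary to P3). Otherwise $\fr$ is proper, and a root in $\Sigma'$ occurs in $\fu_\fp\subseteq\pr\fg$ but not in $\fq+\fu_\fr$. This contradicts \eqref{eq:parab}.
\end{proof}

\subsection{The classification}

\begin{theorem}\label{thm:class}
A primitive pair has one of the following forms, with $\fk$ semisimple.
\begin{enumerate}
\item[I)] $\fd=\fk\ltimes\fk^*$, and $\fg,\fl$ are the stabilizers of $0$ and of a nilpotent element $x$ for the affine action on $\fk^*$.
\item[II)] $\fd=\fk\oplus\fk$ with opposite forms on the summands, $\fl$ is the diagonal, and $\fg$ is the graph of $\sigma=e^{\ad x}s$. Here $s$ is an isometric automorphism of finite order, and $x$ is a nilpotent element fixed by $s$.
\end{enumerate}
The group $\Gamma$ acts through automorphisms of $\fk$ that fix $x$ and, in case II), commute with $s$.
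\end{theorem}
\begin{proof}
Let $\fii$ be a maximal $\Gamma$-stable isotropic ideal. Every ideal of $\fii^\perp/\fii$ stable under $\fd$ and $\Gamma$ is then nondegenerate, hence a direct factor. So $\fii^\perp/\fii$ is the orthogonal sum of its center $Z$ and a semisimple algebra. Since $\fii$ is central in $\fii^\perp$, the semisimple summand lifts uniquely to a semisimple $\Gamma$-stable ideal $\fa$ of $\fd$. Moreover, $\fii^\perp$ is the direct sum of $\fa$ and a solvable ideal.

By Lemma~\ref{lem:isotropic}, $\fg+\fii^\perp=\fd$, and $\fg'=\fg\cap\fii^\perp$ embeds in $\fii^\perp/\fii$ as a Lagrangian subalgebra. Its intersection with $Z$ is isotropic and stable under $\fg$, $\fii^\perp$ and $\Gamma$, so it vanishes. Thus $\fg'$ embeds as an ideal in the projection of $\fg$ to $\fa$. That projection is semisimple by Lemma~\ref{lem:simple}. Hence $\fg'$ is semisimple and lies in $\fa$. It follows that $Z=0$ and that $\fg\cap\fa$ is Lagrangian in $\fa$, so $\fg$ splits along $\fa\oplus\fa^\perp$. The same holds for $\fl$. By Lemma~\ref{lem:product}, either $\fa=0$ or $\fa=\fd$.

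Suppose $\fa=0$. Then $\fii$ is a Lagrangian ideal complementary to $\fg$ and $\fl$, so $\fd=\fk\ltimes\fk^*$ with $\fk=\fg$. A characteristic abelian ideal $\mathfrak b$ of $\fk$ gives the isotropic ideal $\mathfrak b\oplus\ann\mathfrak b$. So $\fk$ is semisimple, by Lemma~\ref{lem:isotropic}. Identify $\fk^*$ with $\fk$. Whitehead's lemma gives a unique $x$ with $\fl=\{(a,[x,a])\}$.

If the semisimple part of $x$ is nonzero, order its eigenvalues lexicographically by real and imaginary part. The nonnegative eigenspaces form a proper $\Gamma$-stable parabolic subalgebra $\fp$, and $\ad x$ is invertible on $\fu_\fp$. The Lagrangian subalgebra
\[
\{(a,[x,a]+b)\mid a\in\fp,\ b\in\fu_\fp\}
\]
is spanned by $(\fu_\fp,0)\subseteq\fg$ and its intersection with $\fl$. This violates P1). So $x$ is nilpotent, and we are in case I).

Suppose $\fa=\fd$. By Lemma~\ref{lem:simple}, the simple ideals of $\fg$ are embedded diagonally in the blocks of a partition of the simple ideals of $\fd$. Isotropy forces each block to have at least two members. A dimension count then shows that it has exactly two, of opposite levels. The same is true for $\fl$. Choose one level from each pair of opposite levels, and let $\fk$ be the sum of the corresponding ideals. Both subalgebras are graphs over $\fk$. We may therefore take $\fl$ to be the diagonal and $\fg$ the graph of an isometric automorphism $\sigma$ commuting with $\Gamma$. Let $\sigma=e^{\ad x}s$ be its Jordan decomposition.

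If $s$ has infinite order, the Zariski closure of $\langle s\rangle$ has a nontrivial cocharacter. This defines a proper parabolic subalgebra $\fp$, stable under $\sigma$ and $\Gamma$, with $\sigma-1$ invertible on $\fu_\fp$. The Lagrangian subalgebra
\[
\{(a,b)\in\fp\oplus\fp\mid b-\sigma a\in\fu_\fp\}
\]
is spanned by the graph of $\sigma|_\fp$ and the diagonal of $\fu_\fp$. This again violates P1), so we are in case II).
\end{proof}

\section{Quantization of primitive pairs}\label{sec:base}

\subsection{Invariants and nilpotent orbits}

In both cases of Theorem~\ref{thm:class}, the second summand of $\fd$ is an ideal complementary to $\fg$. In this section we denote it by $\fii$. Put $A=A_\fg\circledast A_\fl$, and let $B=A^\fii$ be the subalgebra of invariants. Restriction to the orbit of the base point is a surjection $B_0\to\cO(\fd/\fh)^\fii$.

\begin{lemma}\label{lem:slice}
Suppose that $B$ has a closed ideal $\cI$, stable under $\fk$ and $\Gamma$, such that $B/\cI$ is flat and $B\to B/\cI$ deforms this surjection. Then $(\fg,\fl)$ is quantizable.
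\end{lemma}
\begin{proof}
Since $\fii$ acts simply transitively on the formal space $D/G$, the multiplication maps $A_\fg\otimes B\to A$ and $\cO(\fd/\fg)\otimes\cO(\fd/\fh)^\fii\to\cO(\fd/\fh)$ are isomorphisms. By \eqref{eq:twocentral}, $A_\fg\cI=\cI A_\fg$ is an ideal of $A$. The quotient $A_\fg\otimes(B/\cI)$ is flat, with classical limit $\cO(\fd/\fh)$.
\end{proof}

The ideals $\cI$ will come from the following known result.

\begin{theorem}[Losev \cite{Lo}; see also \cite{Pr,LMM}]\label{thm:losev}
To each nilpotent coadjoint orbit $\mathbb O$ of a semisimple Lie algebra $\fz$ one can attach an ideal $I(\mathbb O)\subset U(\fz)$ whose associated variety is $\overline{\mathbb O}$, with multiplicity one, so that $\gamma I(\mathbb O)=I(\gamma\mathbb O)$ for every automorphism $\gamma$ of $\fz$.
\end{theorem}

Here $I(\mathbb O)$ is the kernel of the quantum comoment map from $U(\fz)$ to the canonical (parameter zero) filtered quantization of $\C[\mathbb O]$. The last assertion expresses that this quantization is canonical and that its comoment map is unique. By invariance, multiplicity one means that $\gr I(\mathbb O)$ agrees with the ideal of $\overline{\mathbb O}$ near every point of $\mathbb O$. If $\fz$ is reductive, we add its center to $I(\mathbb O)$.

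Let $\widetilde U(\fz)\subset U(\fz)[\hbar]$ be the Rees algebra, generated over $\C[\hbar]$ by $\hbar\fz$. Let $\widetilde I$ be the Rees ideal of $I(\mathbb O)$. Fix $x\in\mathbb O$, with stabilizer $\fz_x$.

\begin{lemma}\label{lem:orbit}
Let $P$ be a flat pseudocompact associative algebra. Let $\widetilde U(\fz)\to P$ be a homomorphism whose classical limit is the completion of $S(\fz)$ at $x$. Then $P\widetilde I$ is a two-sided ideal, and $P/P\widetilde I$ is flat with classical limit $\cO(\fz/\fz_x)$.
\end{lemma}
\begin{proof}
The left ideal generated by $\widetilde I$ is finitely generated, hence closed. It is two-sided because $\widetilde U(\fz)$ is dense in $P$. The module $T=\widetilde U(\fz)/\widetilde I$ has no $\hbar$-torsion, and
\[
\mathrm{Tor}_1^{\widetilde U(\fz)}(P,T_0)=\mathrm{Tor}_1^{S(\fz)}(P_0,T_0)=0 .
\]
So $\hbar$ is injective on $P\otimes_{\widetilde U(\fz)}T$. The classical limit is given by Theorem~\ref{thm:losev}.
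\end{proof}

\begin{proposition}\label{prop:I}
Pairs of type I) are quantizable.
\end{proposition}
\begin{proof}
Here $A_0$ consists of the formal functions of $(y_1,y_2)\in\fk^*\times\fk^*$ at $(0,x)$, and $B_0$ of the functions of $y_2-y_1$. Since $t$ acts by zero on $B\otimes B$, the algebra $B$ is associative in the ordinary sense.

Each $t_{ij}$ lowers polynomial degree by one. View $a,b\in\fk$ as linear functions of $y_2-y_1$. From $\tau=\mathrm{flip}_{23}\,(1+\hbar t_{23}/2+O(\hbar^2))$ we find that their commutator in $B$ is
\[
-\hbar[a,b]+\hbar^2c(a,b),
\]
where $c$ is an invariant skew form on $\fk$, hence zero. So $\hbar a\mapsto-a$ defines a homomorphism $\widetilde U(\fk)\to B$, equivariant for $\fk$ and $\Gamma$. Apply Lemma~\ref{lem:orbit} at $-x$, and then Lemma~\ref{lem:slice}.
\end{proof}

\subsection{Twisted conjugacy classes}

Consider a pair of type II). The algebra $\fz=\fk^s$ is reductive, and we identify it with its dual using the form of $\fk$. Then $\fh\cong\fk^\sigma=\fz_x$.

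The product of $\widetilde U(\fz)\cong S(\fz)[\hbar]$ is bidifferential \cite{Gu}, so it extends to formal functions at $x$. Lemma~\ref{lem:orbit} gives a flat algebra $N$ with $N_0=\cO(\fz/\fz_x)$ and a homomorphism $\mu:\widetilde U(\fz)\to N$. An element $a\in\fz$ acts on $N$ by $\hbar^{-1}[\mu(\hbar a),\cdot\,]$. Let $\xi\in N_0\otimes\fz$ be the tautological point of the orbit. It acts nilpotently on $N_0\otimes V$ for every finite-dimensional $\fk$-module $V$.

Let $\mathcal M$ be the category of $(\widetilde U(\fz),N)$-bimodules $N\otimes V_1\otimes\dots\otimes V_k$, where the $V_i$ are finite-dimensional $\fk$-modules and $\hbar a$ acts by $\mu(\hbar a)+\hbar\sum_i a_{V_i}$. Let $V^s$ denote $V$ with $a\in\fk$ acting as $s(a)$. The next lemma specializes the cyclotomic associator of \cite{En,EE} to $N$.

\begin{lemma}\label{lem:KZ}
The category $\mathcal M$ is a right module category over the finite-dimensional $\fk$-modules in $\cC(\fk)$. There are natural isomorphisms $E_{X,V}:X\otimes V^s\to X\otimes V$ with $E_{N,V}\equiv e^\xi$ modulo $\hbar$ and
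\begin{align}
E_{X\otimes V,W}&=\beta_{W,V}\,E_{X,W}\,\beta_{V,W^s},\label{eq:oct}\\
E_{X\otimes V,W}\,E_{X,V}&=\beta_{W,V}\,\beta_{V,W}\,E_{X,V\otimes W}.\label{eq:rib}
\end{align}
The constraint $\Psi:(N\otimes V)\otimes W\to N\otimes(V\otimes W)$ is given by a $\fz$-invariant element, congruent to $1$, of the $\hbar$-adic completion of $N\otimes U(\fk)^{\otimes2}$. All these data are invariant under $\Gamma$.
\end{lemma}
\begin{proof}
We recall the construction in order to fix conventions. Let $n$ be the order of $s$, and put $\zeta=e^{2\pi i/n}$ and $\kappa=\hbar/2\pi i$. In this proof $t$ and $C$ denote the canonical tensor and the Casimir element of $\fk$, and $t^\fz$ and $C^\fz$ those of $\fz$. We work in tensor products of $U(\fz)$, placed in position $0$, with copies of $U(\fk)\rtimes\langle s\rangle$. Set
\[
t(a)=(s^a\otimes1)t\quad(a\in\mathbb Z/n),\qquad T_i=t^\fz_{0i}+\tfrac12(C^\fz_i-C_i),
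\]
so that $\sum_at(a)=nt^\fz$. The cyclotomic Knizhnik--Zamolodchikov system is
\[
dY=\kappa\Bigl(n\sum_iT_i\,d\log w_i+\sum_{i<j}\sum_at_{ij}(a)\,d\log(w_j-\zeta^aw_i)\Bigr)Y .
\]
It is flat, by the infinitesimal braid relations and because $T_i+T_j+t^\fz_{ij}$ commutes with all $\fz$-invariant elements in the positions $0,i,j$. It is preserved by $Y\mapsto s_jY(\dots,\zeta w_j,\dots)$.

Let $\Psi_{KZ}$ be the regularized holonomy from $0$ to $1$ of
\[
Y'=\kappa\Bigl(\frac{nT_1}{u}+\sum_a\frac{t_{12}(a)}{u-\zeta^{-a}}\Bigr)Y,
\]
and put $E_{0,1}=s_1e^{\hbar T_1}$. Enriquez's mixed pentagon and octagon identities for $\Psi=\Psi_{KZ}$ read
\begin{gather*}
\Psi_{0,1,23}\Psi_{01,2,3}=\Phi_{KZ}\,\Psi_{0,12,3}\Psi_{0,1,2},\\
E_{01,2}=\Psi_{0,1,2}^{-1}\,e^{\hbar t_{12}/2}\,\Psi_{0,2,1}\,E_{0,2}\,\Psi_{0,2,1}^{-1}\,e^{\hbar t_{12}/2}\,\Psi_{0,1,2}.
\end{gather*}
The first compares the five asymptotic zones of $0<w_1<w_2<w_3$. The second compares two paths from $w_2\gg w_1$ to $\zeta w_2$ in the sector $0<\arg(w_2/w_1)<2\pi/n$: the outer arc, and the path that passes $w_1$, $0$ and $\zeta w_1$. It gives \eqref{eq:oct}. Both sides of \eqref{eq:rib} equal $s_1s_2\exp\hbar(T_1+T_2+t^\fz_{12})$, which commutes with $\Psi_{KZ}$.

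Any two associators are related by a symmetric twist $F\in1+\hbar U(\fk)^{\otimes2}[[\hbar]]$, given by a universal expression in $\hbar t$ \cite{Dr90,LM}. Taking the twist from $\Phi_{KZ}$ to $\Phi$ and putting $\Psi=F_{12}\Psi_{KZ}$, we obtain the same identities for $\Phi$.

It remains to substitute objects of $\mathcal M$ in position $0$. Modulo $\hbar$, the elements $\hbar T_i$ act as the commuting nilpotent operators $\xi_i$, and the elements $\hbar t_{ij}(a)$ act as zero. So all the series converge $\hbar$-adically. The identities persist, because their homogeneous components are identities over $\widetilde U(\fz)$.

Finally, $\log\Psi_{KZ}$ is a Lie series that vanishes when all $t_{12}(a)$ are set to zero. It is therefore a Lie series in the elements $(\ad\hbar T_1)^k(\hbar t_{12}(a))$, each of which is divisible by $\hbar$ in $N\otimes U(\fk)^{\otimes2}$. They tend to zero as $k\to\infty$, since $\ad\hbar T_1$ is locally nilpotent modulo $\hbar$, hence modulo each power of $\hbar$. This proves the assertion about $\Psi$.
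\end{proof}

\begin{proposition}\label{prop:II}
Pairs of type II) are quantizable.
\end{proposition}
\begin{proof}
We first describe $B$. Let $K$ be the simply connected group of $\fk$. The algebra $A_0$ consists of the formal functions on $K\times K$ at $(e^x,1)$, for the action
\[
(a,b)\cdot(y_1,y_2)=(by_1s(a)^{-1},\,by_2a^{-1}).
\]
So $B_0$ is the completion of $\C[K]$ at $e^x$, in the variable $y_2^{-1}y_1$. For finite-dimensional modules $V,V'$ and an invariant pairing $e$ between them, define
\[
b_e:V^s\otimes V'\to B,\qquad b_e(v\otimes v')=e(y_1v,y_2v').
\]
The second copy of $\fk$ acts on the duals of $V$ and $V'$, with tensor $-t$. Because $\Phi$ is group-like, its contribution to $\tau$ is the inverse transpose of the operator $\tau$ of $\cC(\fk)$. Hence, for a second pairing $e'$ on $W\otimes W'$,
\begin{equation}\label{eq:Bprod}
m(b_e\otimes b_{e'})=b_{e''}\circ\beta_{V',W^s},\qquad e''=(e\otimes e')\circ\beta_{V',W}^{-1}.
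\end{equation}

Next put $Q=\Hom_{U(\fz)}(U(\fk),N)$. It is flat, with $Q_0=\cO(\fk/\fz_x)$. A $\fk$-linear map $f:V\to Q$ corresponds to the bimodule map $N\otimes V\to N$, $q\otimes v\mapsto\eps(f(v))q$, and we identify the two. Give $Q$ the product corresponding to
\[
N\otimes(Q\otimes Q)\xrightarrow{\Psi^{-1}}(N\otimes Q)\otimes Q\longrightarrow N\otimes Q\longrightarrow N .
\]
By Lemma~\ref{lem:KZ}, it is well defined and continuous, and it deforms the product of $Q_0$.

The maps $\phi_e=e\circ E_{N,V}:N\otimes V^s\otimes V'\to N$ are natural in $(V,V',e)$. By the Peter--Weyl theorem there is a unique $\fk$-linear map $\phi:\C[K][[\hbar]]\to Q$ with $\phi b_e=\phi_e$. It is $\Gamma$-equivariant. Using naturality of $E$, and then \eqref{eq:oct} and \eqref{eq:rib}, we find
\begin{align*}
m(\phi_e\otimes\phi_{e'})&=(e\otimes e')\,E_{N\otimes V\otimes V',W}\,E_{N,V}\\
&=(e\otimes e')\,\beta_{W,V'}\,\beta_{W,V}\,\beta_{V,W}\,E_{N,V\otimes W}\,\beta_{V',W^s}.
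\end{align*}
Naturality of the braiding with respect to $e$ gives
\[
(e\otimes1)\beta_{W,V'}\beta_{W,V}=1\otimes e,\qquad (1\otimes e)\beta_{V,W}=(e\otimes1)\beta_{V',W}^{-1}.
\]
So $m(\phi_e\otimes\phi_{e'})=\phi_{e''}\beta_{V',W^s}$. By \eqref{eq:Bprod}, $\phi$ is multiplicative.

Write $\phi=\sum\hbar^k\phi_k$, using $Q\cong Q_0[[\hbar]]$. Since $E_{N,V}\equiv e^\xi$, the map $\phi_0$ is restriction to the orbit of $e^x$. We claim that each $\phi_k$ is continuous for the adic topology at $e^x$. Multiplicativity gives
\[
\phi_k(ff')=\phi_0(f)\phi_k(f')+\phi_k(f)\phi_0(f')+c_k(f,f'),
\]
where $c_k$ involves only the coefficients of the two products and the $\phi_i$ with $i<k$. By induction, the right side vanishes to any prescribed order once $f$ and $f'$ vanish to sufficiently high order. This proves the claim.

Thus $\phi$ extends to a multiplicative map $B\to Q$, which is onto by Nakayama's lemma. Lemma~\ref{lem:slice} applies to its kernel.
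\end{proof}

\subsection{Arbitrary pairs}

\begin{theorem}\label{thm:pairs}
Every pair of admissible Lagrangian subalgebras of a quadratic Lie algebra is quantizable.
\end{theorem}
\begin{proof}
We use induction on $\dim\fd$ and, for fixed $\dim\fd$, on $\dim\fg/\fh$. The case $\fd=0$ is trivial.

If P1) fails for $\fm$, then $\fg\cap\fm$ and $\fm\cap\fl$ both strictly contain $\fh$, and Proposition~\ref{prop:tensor} applies. If P2) fails, Proposition~\ref{prop:coind} applies. Suppose that P1) and P2) hold and that P3) fails, say for $\fc\supseteq\fg$. Then $\fl^\fc=\fg$, and Proposition~\ref{prop:trans} applies. In the remaining case the pair is primitive, and we conclude by Theorem~\ref{thm:class} and Propositions~\ref{prop:I} and~\ref{prop:II}.
\end{proof}

\section{Quantization of Poisson homogeneous spaces}\label{sec:main}

\subsection{The formal case}

Let $\fd$ be the double of a Lie bialgebra $\fg$. We recall what we need from \cite[\S\S2--4]{EK}. The forgetful functor $V\mapsto\Hom_\fd(\sM_\fg\otimes\sM_{\fg^*},V)\cong V$ on $\cC(\fd)$ has a monoidal structure, induced by the coproducts of the two modules. It is given by an element $J=1+\hbar r/2+\cdots$ of $U(\fd)^{\otimes2}[[\hbar]]$. With coproduct $J^{-1}\Delta J$, the algebra $U(\fd)[[\hbar]]$ becomes a quasitriangular Hopf algebra $U_\hbar(\fd)$. The quantization $U_\hbar(\fg)$ is the Hopf subalgebra that acts on this functor by precomposition with the maps $(1\otimes y)(\Delta\otimes1)$, for $y\in\Hom_\fd(\sM_\fg\otimes\sM_{\fg^*},\sM_{\fg^*})$. The first tensor factor of the $R$-matrix $J_{21}^{-1}e^{\hbar t/2}J$ lies in $U_\hbar(\fg)$.

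An algebra $R$ in $\cD(\fd)$ thus gives an associative $U_\hbar(\fd)$-module algebra $R^J$, with product $m\circ J$. The generator $1\in\sM_\fg$ corresponds to the morphism $1\otimes\eps$. The description above shows that it is group-like for the twisted coproduct and invariant under $U_\hbar(\fg)$. By \eqref{eq:dual},
\[
\chi(f)=e_\fg\bigl(J(f\otimes1)\bigr)
\]
is then a continuous $U_\hbar(\fg)$-invariant character of $A_\fg^J$ that deforms evaluation. Let $\fn$ be its kernel. In the same way $A^J_{\fg^*}$ has a continuous character, whose kernel we denote by $\fn'$.

\begin{proposition}\label{prop:formal}
Let $(\fg,\fl)$ be a pair, and let $R$ be an algebra as in Proposition~\ref{prop:algebra}, satisfying \eqref{eq:central}. Then $\fn R^J=R^J\fn$, and $Q=R^J/\fn R^J$ is a flat $U_\hbar(\fg)$-module algebra with $Q_0=\cO(\fg/\fh)$. Its Poisson tensor at the base point corresponds to $\fl$ as in Theorem~\ref{thm:drinfeld}.
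\end{proposition}
\begin{proof}
By \eqref{eq:central}, elements of $A_\fg^J$ are moved past elements of $R^J$ by the $R$-matrix or its inverse, with the first tensor factor acting on $A_\fg^J$. That factor preserves $\fn$. So $\fn R^J=R^J\fn$, and this ideal is $U_\hbar(\fg)$-stable.

Choose a continuous linear lift $\cO(\fg/\fh)\to R$. Multiplication gives a map
\begin{equation}\label{eq:free}
A_\fg^J\otimes\cO(\fg/\fh)[[\hbar]]\longrightarrow R^J,
\end{equation}
which is invertible since its classical limit is. Hence $Q\cong\cO(\fg/\fh)[[\hbar]]$.

Finally, $A_\fl^J\to Q$ is onto, and the bracket on $\cO(\fd/\fl)$ is $\sum(e_if)(e^if')$. The differentials of $f$ and $f'$ at the base point are elements $z+\xi$ and $y+\eta$ of $\fl$, and the value of the bracket there is $\xi(y)$.
\end{proof}

\subsection{Star products}

\begin{theorem}\label{thm:main}
Every Poisson homogeneous space $M=G/H$ of a connected Poisson--Lie group has an equivariant quantization.
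\end{theorem}
\begin{proof}
Take $\Gamma=H$ and $\fl$ as in Theorem~\ref{thm:drinfeld}. Theorem~\ref{thm:pairs} provides an algebra $R$ satisfying \eqref{eq:central}. Let $\mathcal R$ be the sheaf of smooth sections of $G\times_HR$. Its sections are maps $\psi$ to $R$ with smooth components and $\psi(gh)=h^{-1}\psi(g)$. By a \emph{bundle map} we mean a $\C[[\hbar]]$-linear map each of whose components is locally a finite linear combination, with smooth coefficients, of components of the argument.

Equip $\mathcal R$ with the pointwise product, and set
\[
(y\psi)(g)=(g^{-1}y)\,\psi(g)\quad(y\in\fd),\qquad \nabla\psi=d\psi+\theta\psi,
\]
where $\theta$ is the left Maurer--Cartan form. Since $\mathrm{Lie}\,H$ acts on $R$ through $\fd$, the operator $\nabla$ descends to a flat connection over $M$. It is a derivation and commutes with $\fd$. As $t$ is $G$-invariant, $\mathcal R$ is a sheaf of algebras in $\cC(\fd)$.

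The group $G$ acts on $A_\fg$. Sending $f\in A_\fg$ to the section $g\mapsto i(g^{-1}f)$ defines an algebra morphism into the flat sections, and \eqref{eq:central} holds for it. As in Proposition~\ref{prop:formal},
\[
\mathcal Q=\mathcal R^J/\fn\mathcal R^J
\]
is a sheaf of $U_\hbar(\fg)$-module algebras, and it inherits $\nabla$.

Over the domain of a local section of $G\to M$, the analogue of \eqref{eq:free} is a bundle map. Its classical limit is that of \eqref{eq:free} preceded by $g^{-1}\otimes1$, so its inverse is a bundle map too. Hence $\mathcal Q$ is locally isomorphic to $\mathcal J[[\hbar]]$, where $\mathcal J=\mathcal Q/\hbar\mathcal Q$ is the sheaf of sections of the infinite jet bundle $G\times_H\cO(\fg/\fh)$. The local isomorphisms reduce to the identity, so a partition of unity combines them into a global one. The product and the action of $U_\hbar(\fg)$ are then given by bundle maps. Moreover $\nabla=\nabla_0+\hbar\alpha$, where $\nabla_0$ is the canonical connection on jets and $\alpha$ is a bundle map.

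We conclude as in \cite{Fe,CFT}. The de Rham complex of $(\mathcal J,\nabla_0)$ retracts onto $C^\infty(M)$, through the jet map $j^\infty$ and evaluation $\eps$. Fedosov's recursion gives a homotopy $\mathsf h$, with $\mathsf h^2=0$ and $\eps\mathsf h=0$, whose components are differential operators. By the perturbation lemma,
\[
f\longmapsto(1+\hbar\,\mathsf h\alpha)^{-1}j^\infty f
\]
is a bijection from $C^\infty(M)[[\hbar]]$ onto the flat sections of $\mathcal Q$, with inverse $\eps$. Transporting the structure gives a bidifferential product and an action of $U_\hbar(\fg)$ by differential operators. They deform the classical ones and satisfy the second identity in \eqref{eq:goal}. After rescaling by a series of functions, the unit is $1$.

The Poisson bracket of this star product satisfies \eqref{eq:paction}, by \eqref{eq:goal}. It therefore differs from the given bracket by a $\fg$-invariant bivector field. This field vanishes at the base point by Proposition~\ref{prop:formal}, hence everywhere.
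\end{proof}

\subsection{Coisotropic subalgebras}

One more tensor product of bimodules gives the second result.

\begin{theorem}\label{thm:coideal}
Let $\fh$ be a coisotropic subalgebra of a finite-dimensional complex Lie bialgebra $\fg$. Then $U_\hbar(\fg)$ has a closed right coideal subalgebra $C$ with $C\cap\hbar U_\hbar(\fg)=\hbar C$ and $C/\hbar C=U(\fh)$.
\end{theorem}
\begin{proof}
Take $\Gamma$ trivial. The subspace $\fl=\fh\oplus\ann\fh$ is a Lagrangian subalgebra lying between $\fg$ and $\fg^*$. Let $R$ and $Q$ be as in Proposition~\ref{prop:formal}, and let $X'$ be a bimodule deformation of $(\fl,\fg^*)$. By Proposition~\ref{prop:tensor}, $X=R\otimes_{A_\fl}X'$ is a bimodule deformation of $(\fg,\fg^*)$. Since $\fg\cap\fg^*=0$, the map $A_\fg\otimes A_{\fg^*}\to X$ is an isomorphism. Thus
\[
X^J/(\fn X^J+X^J\fn')\cong\C[[\hbar]].
\]
As $R^J\fn=\fn R^J$, this quotient is a $Q$-module. So $Q$ has a continuous character $\chi_Q$, which necessarily deforms evaluation.

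Let $Q^\vee$ be the continuous dual of $Q$, and define $p:U_\hbar(\fg)\to Q^\vee$ by $p(u)(q)=\chi_Q(uq)$. This is a map of coalgebras and of right $U_\hbar(\fg)$-modules. Its classical limit is $U(\fg)\to U(\fg)/\fh U(\fg)$. Put
\[
C=\{u\in U_\hbar(\fg)\mid(p\otimes1)\Delta u=p(1)\otimes u\}.
\]
This is a subalgebra, because $p$ is a map of right modules. It is also the zeroth cohomology of the cobar complex $(Q^\vee)^{\otimes\bullet}\otimes U_\hbar(\fg)$. By the Poincar\'e--Birkhoff--Witt theorem, $U(\fg)$ is a cofree comodule over $U(\fg)/\fh U(\fg)$, with coinvariants $U(\fh)$. So the classical limit of the complex is exact in positive degrees. It follows that $C$ is a direct summand of $U_\hbar(\fg)$ over $\C[[\hbar]]$, with classical limit $U(\fh)$. Coassociativity gives $\Delta C\subseteq C\otimes U_\hbar(\fg)$.
\end{proof}

\end{document}
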